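# The sharp Li–Yau inequality on step-two nilpotent Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every positive solution of the heat equation on a step-two nilpotent Lie group, Riemannian or sub-Riemannian, satisfies
$$|\nabla\log u|^2-\partial_t\log u\le \frac N{2t}.$$
The time derivative has the optimal coefficient one, and $N$ depends only on the number of vector fields. More strongly, we prove a matrix inequality of Hamilton type. The Harnack inequality with the Euclidean Gaussian constant follows. The inequality is false on the Engel group, so the step restriction cannot be dropped.

## 1. Introduction

Given vector fields $X_1,\dots,X_n$, write $\nabla=(X_1,\dots,X_n)$, $\Delta=\sum X_i^2$ and $X_v=\sum v_iX_i$. Let $d$ be the Carnot–Carathéodory distance. A Li–Yau inequality is a bound
$$|\nabla\log u|^2-\alpha\,\partial_t\log u\le \frac N{2t}\tag{1}$$
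for all positive solutions of $\partial_tu=\Delta u$. It is called *sharp* when $\alpha=1$. In that case it is the second-order estimate $\Delta\log u\ge -N/(2t)$. On a Carnot group, the solutions $e^{ax_1+a^2t}$ rule out $\alpha<1$.

### Previous results

Li and Yau [LY] proved the sharp inequality on complete manifolds with nonnegative Ricci curvature. Hamilton [Ha] proved a matrix version under stronger curvature assumptions. Finding a sharp form in the presence of negative Ricci curvature is a long-standing problem [CLN, Problem 10.5]. Q. S. Zhang [Z] obtained $\alpha=1$ on compact manifolds, with additional terms depending on curvature and diameter. He also observed that $\alpha=1$ is impossible on hyperbolic space.

In sub-Riemannian geometry there is no lower Ricci bound at all. Li–Yau inequalities in this setting go back to Cao and Yau [CY].

- Bakry, Baudoin, Bonnefont and Qian [BBBQ] proved (1) on the Heisenberg group with $\alpha=(3a-1)/(a-1)$ for every $a>2$. Their computations show that every choice of auxiliary function in their method gives $\alpha>1$.
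- Baudoin and Garofalo [BG] proved (1) on all step-two Carnot groups with $\alpha=1+3\kappa/(2\rho_2)>1$, where $\kappa,\rho_2$ are structure constants. See also [Qi].
- The recent preprint [D], of which I have seen only excerpts, treats Li–Yau inequalities on Dirichlet spaces, with applications to all Lie groups of polynomial growth. Theorem C below shows that $\alpha=1$ is false in that generality.

I know of no previous proof of the case $\alpha=1$, even on the three-dimensional Heisenberg group.

### New results

**Theorem A.** For each $n$ there is a constant $c_n$ with the following property. Let $X_1,\dots,X_n$ be complete smooth vector fields on a manifold $\mathcal M$, with $[X_i,[X_j,X_k]]=0$ for all $i,j,k$. Then every smooth positive solution of $\partial_tu=\Delta u$ on $\mathcal M\times(0,t_0)$ satisfies
$$X_v^2\log u\ge-\frac{c_n|v|^2}{2t}\quad(v\in\mathbb R^n),\qquad \big|[X_i,X_j]\log u\big|\le\frac{c_n}{t}.\tag{2}$$
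In particular, (1) holds with $\alpha=1$ and $N=nc_n$.

The theorem covers all step-two Carnot groups, their quotients, and the Grushin operator $\partial_x^2+x^2\partial_y^2$. It also covers every left-invariant Riemannian metric on a step-two nilpotent group, although these metrics have directions of negative Ricci curvature. We do not optimize $c_n$.

**Corollary B.** With $N=nc_n$, these solutions satisfy
$$u(g,s)\le u(g',t)\Big(\frac ts\Big)^{N/2}\exp\frac{d(g,g')^2}{4(t-s)},\qquad 0<s<t<t_0.\tag{3}$$
On a step-two Carnot group of homogeneous dimension $Q$, let $p_t$ be the heat kernel at the identity $o$. Put $d(g)=d(o,g)$ and $h_t=e^{d^2/4t}p_t$. Then
$$p_t(g)\ge e^{-1/4}p_t(o)\Big(2+\frac{d(g)^2}{t}\Big)^{-(N-Q)/2}e^{-d(g)^2/4t}.\tag{4}$$
Along every constant-speed minimizing geodesic $\gamma:[0,1]\to\mathcal M$ from $o$,
$$s^{N/2}h_{st}(\gamma(s))\le h_t(\gamma(1)),\qquad 0<s\le1.\tag{5}$$

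**Theorem C.**

1. If a Carnot group has the Engel group as a graded quotient, then (1) with $\alpha=1$ fails for every $N$. Hence a Carnot group that is free, or has rank two, satisfies the sharp Li–Yau inequality if and only if its step is at most two.
2. On the three-dimensional Heisenberg group, the best $N$ for $\alpha=1$ is strictly larger than $5$.

Part 1 parallels the failure of the measure contraction property found by Borza and Rizzi [BoR]. Part 2 shows that the best $N$ can exceed the measure contraction exponent, which is $5$ for this group [J].

### The method

Our method has a parallel in the work of Mao and Zhang [MZ] on a different inequality, $|\nabla e^{t\Delta}f|\le Ce^{t\Delta}|\nabla f|$. They remove the exponential factor from the heat kernel and reduce their problem to a contraction property of the remaining factor. They also use the small-time formula
$$h_t(\exp\lambda)\sim C\,t^{-\nu/2}\operatorname{Jac}(\exp)(\lambda)^{-1/2}\tag{6}$$
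to compare Jacobians without computing them [MZ, Lemma 5.2]. Here $\nu$ is the topological dimension, $\exp$ is the sub-Riemannian exponential map, and $\lambda$ is a minimizing covector whose endpoint is off the cut locus.

Letting $t\to0$ in (5) and using (6) gives
$$\operatorname{Jac}(\exp)(s\lambda)\ge s^{N-\nu}\operatorname{Jac}(\exp)(\lambda).$$
By [MZ, Proposition 3.2], this is the measure contraction property $\mathrm{MCP}(0,N)$. Thus the theorem of Badreddine and Rifford [BR] for step-two Carnot groups is a small-time limit of Theorem A.

Formula (6) is not uniform near the cut locus. We write the heat kernel as a mixture of densities, each satisfying an analogue of (6) *everywhere, within a factor of two*. The mixture gives the first $M$ Fourier modes of Brownian motion equal weight. A comparison of two Jacobians, neither of which is computed, then controls Brownian motion conditioned on an arbitrary endpoint and area.

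We also use Lévy's Fourier expansion of the area [Le] and Cramér's exponential tilting. Saddle-point methods for these kernels appear in [Li], and Gaussian shifts with a prescribed effect on the area appear in [ABBF].

## 2. Reduction to a conditional moment bound

We may assume $n\ge2$, adding a zero vector field if necessary. Put $x\wedge y=xy^T-yx^T$. The free step-two group is $\mathbb F=\mathbb R^n\times\mathfrak{so}(n)$, with product
$$(x,A)(x',A')=(x+x',A+A'+\tfrac12x\wedge x').$$
Its left-invariant fields are $X_vf(g)=\frac d{dr}f(g\cdot(rv,0))|_{r=0}$. The bracket $[X_v,X_w]$ is differentiation in $A$ in the direction $v\wedge w$.

Let $B$ be standard Brownian motion in $\mathbb R^n$ on $[0,1]$, and set
$$\mathcal A=\tfrac12\int_0^1B\wedge dB,\qquad F=(B_1,\mathcal A).$$
The density of $F$ is the heat kernel $q=p_{1/2}$ of $\mathbb F$. It is smooth and positive, and $q(g^{-1})=q(g)$.

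Define
$$K=\sup\big\{f(0)^2:\ f\in\operatorname{span}_{\mathbb R}(1,B^1,\dots,B^n),\ \|f\|_{L^2[0,1]}\le1\big\}.$$

**Proposition 1.** There is a constant $c=c(n)$ such that $\mathbb E[K\mid F]\le c$ almost surely.

This is proved in Sections 3–5. We first show why it gives the required convexity.

**Lemma 2.** Proposition 1 implies $X_v^2\log q\ge-c$ for all unit vectors $v$.

*Proof.* Write $B=\beta v+B^\perp$, where $B^\perp$ is orthogonal to $v$. The scalar Brownian motion $\beta$ is independent of $B^\perp$. Integration by parts gives
$$\mathcal A=\tfrac12\int_0^1 B^\perp\wedge dB^\perp+\tfrac12\beta_1\,v\wedge B_1^\perp+\Big(\int_0^1B^\perp d\beta\Big)\wedge v.\tag{7}$$

In the span of $1$ and the components of $B^\perp$, let $\phi$ represent evaluation at $0$ for the $L^2$ inner product. It is a measurable function of $B^\perp$, and
$$\int_0^1\phi=1,\qquad\int_0^1\phi B^\perp=0,\qquad\|\phi\|_2^2\le K.$$
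By (7), replacing $\beta$ by $\beta+r\int_0^{\cdot}\phi$ replaces $F$ by $\tau_rF$, where $\tau_r=(rv,0)$.

Apply the Cameron–Martin formula conditionally on $B^\perp$. For every Borel $\psi\ge0$,
$$\int\psi(g)q(\tau_rg)\,dg=\mathbb E\,\psi(\tau_{-r}F)=\mathbb E\Big[\psi(F)\,e^{-r\int\phi\,d\beta-r^2\|\phi\|_2^2/2}\Big].$$
So $q(\tau_rF)/q(F)$ is the conditional expectation of this exponential given $F$. The conditional Cauchy–Schwarz and Jensen inequalities give
$$\frac{\sqrt{q(\tau_rF)\,q(\tau_{-r}F)}}{q(F)}\ge\mathbb E\big[e^{-r^2\|\phi\|_2^2/2}\mid F\big]\ge e^{-cr^2/2}.$$

By continuity, $q(\tau_rg)q(\tau_{-r}g)\ge e^{-cr^2}q(g)^2$ for every $g$. Inversion turns this into $q(g\tau_r)q(g\tau_{-r})\ge e^{-cr^2}q(g)^2$. Take logarithms, divide by $r^2$ and let $r\to0$. ∎

## 3. Splitting and tilting the Fourier modes

Write $\mathcal{CN}(a,G)$ for the circular complex Gaussian law on $\mathbb C^n$ with mean $a$ and covariance $G$. Let $\mathfrak h=i\,\mathfrak{so}(n)$, a real vector space of Hermitian matrices of dimension $D=n(n-1)/2$. Give it the inner product $\langle T,T'\rangle=\operatorname{tr}(TT')$. For matrices, $|\cdot|$ is the Hilbert–Schmidt norm and $\|\cdot\|$ is the operator norm.

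Every $H\in\mathfrak h$ has spectrum symmetric about zero, and $x^THx=0$ for real $x$.

### Lévy's expansion

For $k\ge1$, put
$$x=B_1,\qquad z_k=\int_0^1e^{-2\pi iks}dB_s,\qquad \xi_k=\frac{z_k-x}{\sqrt k},\qquad w_k=\frac{\xi_k}{\sqrt k}.$$
The $z_k$ are independent $\mathcal{CN}(0,I)$ vectors, independent of $x$. Together with $x$ they determine $B$. Almost surely,
$$w_k=2\pi i\int_0^1B_se^{-2\pi iks}ds,\qquad \int_0^1B_s\,ds=\frac x2-\frac1\pi\sum_{k\ge1}\operatorname{Im}w_k,\tag{8}$$
and
$$S:=i\pi\mathcal A=\sum_{k\ge1}i\operatorname{Im}(\xi_k\xi_k^*).\tag{9}$$

The first identity in (8) is integration by parts. The second follows by integrating $1-s=\frac12+\sum_k\frac{\sin2\pi ks}{\pi k}$ against $dB_s$. Formula (9) is Lévy's expansion. Its $\ell$-th partial sum $S_\ell$ is $i\pi$ times the area of the path with velocity $x+2\operatorname{Re}\sum_{k\le\ell}z_ke^{2\pi iks}$, and these sums form an $L^2$-bounded martingale.

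We write $S_\infty=S$. For $T\in\mathfrak h$,
$$\langle T,S_\ell\rangle=\sum_{k\le\ell}\xi_k^*T\xi_k.$$

### Splitting

Let $M$ be a positive integer. It will be fixed in Lemma 6, depending only on $n$. **In Sections 3–5, constants $C$ depend only on $n$ and $M$.**

Given $x$, the $\xi_k$ are independent with laws $\mathcal{CN}(-x/\sqrt k,k^{-1}I)$. On an enlarged probability space we can therefore write, for $k\le M$,
$$\xi_k=a_k+\xi_k',\qquad a_k\sim\mathcal{CN}\big(-x/\sqrt k,(k^{-1}-M^{-1})I\big),\qquad \xi_k'\sim\mathcal{CN}(0,M^{-1}I).$$
All these summands and the remaining modes are independent given $x$. For $k>M$, set $a_k=-x/\sqrt k$.

We now condition on $\theta=(x,a_1,\dots,a_M)$ and call the conditional law $\mathbf P_0$. Under $\mathbf P_0$ the modes are independent, and
$$\xi_k\sim\mathcal{CN}(a_k,m_k^{-1}I),\qquad m_k=\max(k,M).$$
Our estimates will be uniform in $\theta$.

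### Tilting

Let $\Omega=\{H\in\mathfrak h:\|H\|<M\}$. For $H\in\Omega$, put
$$G_k=(m_k-H)^{-1},\qquad\mu_k=m_kG_ka_k,\qquad\Psi(H)=\log\mathbf E_0e^{\langle H,S\rangle}.$$

**Lemma 3.** The function $\Psi$ is finite on $\Omega$. Under $\mathbf P_H=e^{\langle H,S\rangle-\Psi(H)}\mathbf P_0$, the $\xi_k$ are independent with laws $\mathcal{CN}(\mu_k,G_k)$. The map
$$H\longmapsto\nabla\Psi(H)=\mathbf E_HS$$
is a diffeomorphism from $\Omega$ onto $\mathfrak h$.

*Proof.* Completing the square shows that tilting the law of $\xi_k$ by $e^{\xi_k^*H\xi_k}$ gives $\mathcal{CN}(\mu_k,G_k)$. The logarithm of the normalizing constant is
$$\Psi_k(H)=-\log\det(I-H/m_k)+a_k^*(m_k^2G_k-m_k)a_k.$$

Since $\operatorname{tr}H=0$ and $x^THx=0$, we have $\Psi_k(H)=O_{\theta,H}(k^{-2})$. The same holds for $(1+\varepsilon)H$ when $\varepsilon>0$ is small. Hence $e^{\langle H,S_\ell\rangle}$ is bounded in $L^{1+\varepsilon}$ and converges in $L^1$. This proves $\Psi=\sum\Psi_k<\infty$ and the description of $\mathbf P_H$.

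As a finite logarithmic moment generating function, $\Psi$ is smooth on $\Omega$. Its Hessian is the covariance of $S$ under $\mathbf P_H$. This is positive definite, since $\xi_1^*T\xi_1$ is nonconstant for $T\ne0$.

For $k>M$ we have $\mathbf E_0\xi_k^*H\xi_k=0$, so $\Psi_k\ge0$ by Jensen's inequality. For $k\le M$, symmetry of the spectrum gives
$$\Psi_k(H)\ge-\log(1-\|H\|^2/M^2)-M|a_k|^2.$$
Thus $\Psi\to\infty$ at $\partial\Omega$. For each $\sigma\in\mathfrak h$, the strictly convex function $\Psi(H)-\langle H,\sigma\rangle$ therefore has exactly one critical point in the bounded convex set $\Omega$. The inverse function theorem finishes the proof. ∎

Under $\mathbf P_H$, write $\xi_k=\mu_k+G_k^{1/2}\zeta_k$ with independent $\zeta_k\sim\mathcal{CN}(0,I)$. For $T\in\mathfrak h$,
$$\xi_k^*T\xi_k-\mathbf E_H\xi_k^*T\xi_k=\zeta_k^*R_k\zeta_k-\operatorname{tr}R_k+2\operatorname{Re}(b_k^*\zeta_k),\tag{10}$$
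where
$$R_k=G_k^{1/2}TG_k^{1/2},\qquad b_k=G_k^{1/2}T\mu_k.$$
The variance of (10) is $v_k(T)=|R_k|^2+2|b_k|^2$. Let $V_\ell=\sum_{k\le\ell}v_k$ be the covariance form of $S_\ell$. In particular, $\det V_\infty$ is the Jacobian of $\nabla\Psi$ at $H$.

## 4. Uniform control of the conditioned path

Set
$$L=2M+n,\qquad J_1=\{2M+1,\dots,L\},\qquad J_2=\{L+1,\dots,L+n\}.$$
For $H\in\Omega$ and $k>2M$,
$$\frac{2}{3k}I\le G_k\le\frac2kI,\qquad \mu_k=-\sqrt k\,G_kx.\tag{11}$$

### Comparison of Jacobians

**Lemma 4.** Let $H\in\Omega$, $y\in\mathbb C^n$ and $r(k)=y^T(k-H)^{-1}x$. For $J\in\{J_1,J_2\}$ and every $k>2M$,
$$|y^Tx|+k|r(k)|+k^2\Big|r(k)-\frac{y^Tx}{k}\Big|\le C\max_{j\in J}|r(j)|.$$

*Proof.* Let $\chi(k)=\det(k-H)$. This monic polynomial has degree $n$ and coefficients bounded by $C$. Also $\chi(k)\ge(k/2)^n$ for $k>2M$.

By Cramer's rule, $r=P/\chi$, where $\deg P\le n-1$ and the coefficient of $k^{n-1}$ in $P$ is $y^Tx$. Lagrange interpolation at the $n$ points of $J$ bounds every coefficient of $P$ by $C\max_J|r|$. This bounds the first two terms. For the third, write
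$$r(k)-\frac{y^Tx}{k}=\frac{kP(k)-(y^Tx)\chi(k)}{k\chi(k)}$$
and note that the numerator has degree at most $n-1$. ∎

**Lemma 5.** We have $V_\infty\le CV_L$. Hence $\det V_\infty\le C\det V_L$.

*Proof.* By (11), for $k>2M$ the variance $v_k(T)$ is comparable, with absolute constants, to
$$k^{-2}|T|^2+|T(k-H)^{-1}x|^2.$$
Apply Lemma 4 with $J=J_1$ and with $y^T$ equal to each row of $T$. For $k>L$ we obtain $v_k(T)\le Ck^{-2}\sum_{j\in J_1}v_j(T)$. Sum over $k$. ∎

### A uniform local limit theorem

The next lemma is where the equal weight of the first $M$ modes is used.

**Lemma 6.** One can choose $M=M(n)$ so that the following holds for all $\theta$, all $H\in\Omega$ and all $M\le\ell\le\infty$. Under $\mathbf P_H$, the vector $S_\ell$ has a $C^1$ density $\rho_\ell^H$. With $\Gamma_\ell=(2\pi)^{-D/2}(\det V_\ell)^{-1/2}$,
$$\sup\rho^H_\ell\le\tfrac32\Gamma_\ell,\qquad\rho_\ell^H(\mathbf E_HS_\ell)\ge\tfrac12\Gamma_\ell,\qquad\sup|\nabla\rho_\ell^H|\le C\,\Gamma_\ell.$$

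*Proof.* Fix $T\in\mathfrak h$ and put $V=V_\ell(T)$. Diagonalize each $R_k$ with $k\le\ell$. List all their eigenvalues as $\lambda_j$, and the corresponding coordinates of the $b_k$ as $\beta_j$. Then $V=\sum_j(\lambda_j^2+2|\beta_j|^2)$. By (10),
$$\varphi(T):=\mathbf E_He^{i\langle T,S_\ell-\mathbf E_HS_\ell\rangle}=\prod_j\frac{e^{-i\lambda_j}}{1-i\lambda_j}\exp\Big(-\frac{|\beta_j|^2}{1-i\lambda_j}\Big).$$
For $\ell=\infty$ this follows by passing to the limit, since $V_\infty$ is finite.

We have $R_1=\dots=R_M$. Moreover $R_k=E_kR_1E_k^*$, where $E_k=G_k^{1/2}G_1^{-1/2}$ is a contraction. So $\lambda:=\max_j|\lambda_j|$ equals $\|R_1\|$ and is attained at least $M$ times. In particular, $\lambda^2\le V/M$.

For real $s$,
$$\big|-is-\log(1-is)+s^2/2\big|\le|s|^3/3,\qquad\big|(1-is)^{-1}-1\big|\le|s|.$$
It follows that
$$\varphi(T)=e^{-V/2+\varepsilon},\qquad|\varepsilon|\le\lambda V\le V^{3/2}/\sqrt M.\tag{12}$$

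For a global bound, put $y=1+\lambda^2$ and consider
$$-\log|\varphi(T)|=\sum_j\Big(\tfrac12\log(1+\lambda_j^2)+\frac{|\beta_j|^2}{1+\lambda_j^2}\Big).$$
This is at least $\frac M2\log y$, by the multiplicity of $\lambda$. It is also at least $V/(2y)$, because $\log(1+s)\ge s/(1+s)$. Averaging the two bounds gives
$$-\log|\varphi(T)|\ge\frac M4\Big(\log y+\frac V{My}\Big)\ge\frac M4\log\Big(y+\frac VM\Big)\ge\frac M4\log\Big(1+\frac VM\Big).\tag{13}$$

Now regard $V_\ell$ as a positive operator and substitute $T=V_\ell^{-1/2}\tau$, so that $V=|\tau|^2$. By (12) and (13),
$$\big|\varphi-e^{-|\tau|^2/2}\big|\le\min\Big\{e^{|\tau|^3/\sqrt M}-1,\ \big(1+|\tau|^2/M\big)^{-M/4}+e^{-|\tau|^2/2}\Big\}.$$
The right side does not involve $\theta$, $H$ or $\ell$. It decreases to zero as $M\to\infty$, and it is integrable on $\mathbb R^D$ for $M\ge2D+4$. Fix $M\ge2D+4$ so large that its integral is at most $\frac12(2\pi)^{D/2}$. Fourier inversion gives the first two bounds.

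Finally, $G_1\ge(2M)^{-1}I$, so $V_\ell(T)\ge M|R_1|^2\ge|T|^2/(4M)$. Hence $|T|\le2\sqrt M|\tau|$, and (13) gives $\int|T||\varphi(T)|\,dT\le C\,\Gamma_\ell$. This proves the $C^1$ regularity and the gradient bound. ∎

Given $\sigma\in\mathfrak h$, let $H(\sigma)=(\nabla\Psi)^{-1}(\sigma)$. For every $H\in\Omega$, the continuous densities satisfy
$$\rho_\infty^0(\sigma)=e^{\Psi(H)-\langle H,\sigma\rangle}\rho_\infty^H(\sigma).\tag{14}$$
Taking $H=H(\sigma)$, we see that $\rho_\infty^0(\sigma)$ lies between $\frac12$ and $\frac32$ times
$$(2\pi)^{-D/2}\,e^{\Psi(H)-\langle H,\sigma\rangle}\operatorname{Jac}(\nabla\Psi)(H)^{-1/2}.$$
This is the uniform analogue of (6). In particular, $\rho_\infty^0$ is positive everywhere.

### The high modes after conditioning

Let $\eta=(\xi_k)_{k>L}$.

**Proposition 7.** Under $\mathbf P_0$, there is a version $\nu_\sigma$ of the conditional law of $\eta$ given $S=\sigma$ such that, for every $\sigma\in\mathfrak h$,
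$$\nu_\sigma(d\eta)\le C\,\mathbf P_{H(\sigma)}(d\eta).\tag{15}$$
Moreover, $|\nabla\log\rho_\infty^0|\le C$ on $\mathfrak h$.

*Proof.* Write $S=S_L+S'(\eta)$. Since $S_L$ and $\eta$ are independent, a version of the conditional law is
$$\nu_\sigma(d\eta)=\frac{\rho_L^0(\sigma-S'(\eta))}{\rho_\infty^0(\sigma)}\,\mathbf P_0(d\eta).$$
For any $H\in\Omega$ we have
$$\rho_L^H(\sigma')=e^{\langle H,\sigma'\rangle-\sum_{k\le L}\Psi_k}\rho_L^0(\sigma'),\qquad\mathbf P_H(d\eta)=e^{\langle H,S'(\eta)\rangle-\sum_{k>L}\Psi_k}\mathbf P_0(d\eta).$$
Combining these with (14), the exponential factors cancel:
$$\nu_\sigma(d\eta)=\frac{\rho_L^H(\sigma-S'(\eta))}{\rho_\infty^H(\sigma)}\,\mathbf P_H(d\eta).$$
Choose $H=H(\sigma)$. By Lemma 6 the fraction is at most $3(\det V_\infty/\det V_L)^{1/2}$. By Lemma 5 this is at most $C$.

For the last assertion, differentiate (14) with $H$ fixed and then take $H=H(\sigma)$. Lemma 6 gives
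$$|\nabla\log\rho_\infty^0(\sigma)|\le|H|+\frac{|\nabla\rho_\infty^H(\sigma)|}{\rho_\infty^H(\sigma)}\le C.\qquad∎$$

## 5. Proof of Proposition 1

We first bound $K$ by a quantity that does not involve the low modes. Fix $H\in\Omega$ and put
$$\epsilon_k=w_k+(k-H)^{-1}x\quad(k>L),\qquad U_H=\sum_{k\in J_2}|\epsilon_k|+\Big|\sum_{k>L}\operatorname{Im}\epsilon_k\Big|.$$
The series converges whenever the series in (8) does, by Lemma 4.

Let $W$ be the real $(n+4)\times n$ matrix with rows $(\operatorname{Re}w_k)^T$ for $L<k\le L+n+4$. Let $s_{\min}=\min_{|y|=1}|Wy|$. For fixed $x$ and $H$, both $U_H$ and $s_{\min}$ are functions of $\eta$.

**Step 1: a pathwise bound.** On the event where (8) holds, we claim that for every $H\in\Omega$,
$$K\le C\big(1+U_H^2\,s_{\min}^{-2}\big).\tag{16}$$

Let $f=f(0)+y^TB$, with $y\in\mathbb R^n$ and $\|f\|_2\le1$. By (8), $|y^Tw_k|\le2\pi$ for every $k\ge1$, and
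$$f(0)=\int_0^1f-\frac{y^Tx}2+\frac1\pi\sum_{k\ge1}\operatorname{Im}(y^Tw_k).\tag{17}$$
In particular $|Wy|\le C$, so $|y|\le C/s_{\min}$.

Put $r(k)=y^T(k-H)^{-1}x$. For $k>L$ we have $y^Tw_k=y^T\epsilon_k-r(k)$. Therefore
$$\max_{J_2}|r|\le2\pi+|y|U_H.$$
Since $y^Tx$ is real, Lemma 4 gives
$$|y^Tx|+\sum_{k>L}|\operatorname{Im}r(k)|\le C(1+|y|U_H).$$

In (17), the integral and the terms with $k\le L$ are bounded by $C$. The remaining terms are bounded by the last display and the definition of $U_H$. Hence
$$|f(0)|\le C(1+|y|U_H)\le C(1+U_H/s_{\min}),$$
which proves (16).

**Step 2: moments under $\mathbf P_H$.** By Lemma 3 and (11), the $\epsilon_k$ are independent with laws $\mathcal{CN}(0,G_k/k)$, and $G_k/k\le2k^{-2}I$. So $U_H$ is a sum of $n+1$ norms of centered Gaussian vectors with bounded covariances. Thus
$$\mathbf E_HU_H^4\le C.$$

The rows of $W$ are independent Gaussian vectors with covariances at least $\delta^2I$, where $\delta^{-2}=3(L+n+4)^2$. So $W$ has the law of $W_0+\delta W_1$, where $W_1$ has independent standard normal entries and is independent of $W_0$.

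We use the standard column-distance argument for the least singular value, as in [RV]. Let $d_j$ be the distance from the $j$-th column of $W$ to the span of the other columns. Since $|Wy|\ge|y_j|d_j$ for each $j$,
$$s_{\min}\ge n^{-1/2}\min_jd_j.$$
Condition on $W_0$ and the other columns. Their span has codimension at least five. Hence $d_j$ is at least the norm of a Gaussian vector in $\mathbb R^5$ with covariance $\delta^2I$ and some mean. The density of this vector is bounded by $C$, and $|z|^{-4}$ is integrable near zero in $\mathbb R^5$. Therefore $\mathbf E_Hd_j^{-4}\le C$, and so $\mathbf E_Hs_{\min}^{-4}\le C$.

By Cauchy–Schwarz,
$$\mathbf E_H\big[U_H^2\,s_{\min}^{-2}\big]\le C.\tag{18}$$

**Step 3: conditioning.** For almost every $\theta$, the identities (8) hold $\mathbf P_0$-almost surely. Since (16) then holds for all $H$ simultaneously, we may use it with $H=H(S)$. By (15) and (18), for almost every $\sigma$,
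$$\mathbf E_0[K\mid S=\sigma]\le C\int\big(1+U_{H(\sigma)}^2s_{\min}^{-2}\big)\,d\nu_\sigma\le C.$$
Since $F$ is a function of $(x,S)$, this gives $\mathbf E_0[K\psi(F)]\le C\,\mathbf E_0\psi(F)$ for every Borel $\psi\ge0$. Integrating over $\theta$ proves Proposition 1. ∎

## 6. Proofs of Theorem A and Corollary B

**The heat kernel of $\mathbb F$.** Lemma 2 now gives $X_v^2\log q\ge-c|v|^2$.

By Proposition 7, $\rho_\infty^0(\sigma+\sigma')\le e^{C|\sigma'|}\rho_\infty^0(\sigma)$. Integrating over $a_1,\dots,a_M$ with $x$ fixed gives
$$q(x,A+A')\le e^{C\pi|A'|}q(x,A).$$
This holds first almost everywhere, and then everywhere by continuity.

The kernel $p_t(x,A)$ is a multiple, depending only on $t$, of $q(x/\sqrt{2t},A/(2t))$. So for a suitable $c_n$:

- **(a)** for all $g$ and $v$, the function $r\mapsto e^{c_nr^2|v|^2/(4t)}p_t(g\cdot(rv,0))$ is log-convex;
- **(b)** for all $g,r,i,j$, we have $p_t(g\cdot(0,r\,e_i\wedge e_j))\le e^{c_n|r|/t}p_t(g)$.

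**Positive solutions on $\mathbb F$.** We use Widder's representation theorem on Carnot groups [BU]: every nonnegative solution on $\mathbb F\times(0,t_0)$ satisfies
$$u(g,t)=\int u(g',s)\,p_{t-s}(g'^{-1}g)\,dg',\qquad0<s<t<t_0.$$
Properties (a) and (b) are preserved by left translations and by positive mixtures; for (a) this is Hölder's inequality. Thus $u(\cdot,t)$ has both properties with $t-s$ in place of $t$. Differentiating in $r$ and letting $s\downarrow0$ gives (2). A similar passage from the kernel to all solutions is used in [Z].

**General vector fields.** The fields $X_i$ are complete and generate a finite-dimensional Lie algebra, which is a quotient of the Lie algebra of $\mathbb F$. By Palais's theorem [Pa], they are induced by a smooth right action of $\mathbb F$ on $\mathcal M$.

For $m\in\mathcal M$, the function $(g,t)\mapsto u(m\cdot g,t)$ is a positive solution on $\mathbb F$. Applying (2) to it at the identity gives (2) for $u$ at $m$. Finally, sum over $v=e_1,\dots,e_n$ and use
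$$\Delta\log u=\partial_t\log u-|\nabla\log u|^2.$$
This proves Theorem A. ∎

**Proof of Corollary B.** Along a horizontal curve $\gamma:[s,t]\to\mathcal M$, Theorem A gives
$$\frac d{d\tau}\log u(\gamma(\tau),\tau)\ge|\nabla\log u|^2-|\dot\gamma||\nabla\log u|-\frac N{2\tau}\ge-\frac{|\dot\gamma|^2}4-\frac N{2\tau}.$$
Integrating and optimizing over $\gamma$ gives (3).

For (4), apply (3) to the heat kernel between $(o,s)$ and $(g,t)$, with $s=t/(2+d(g)^2/t)$. Then use $p_s(o)=(t/s)^{Q/2}p_t(o)$ and
$$\frac{d(g)^2}{4(t-s)}\le\frac{d(g)^2}{4t}+\frac14.$$
For (5), apply (3) between $(\gamma(s),st)$ and $(\gamma(1),t)$. ∎

## 7. Proof of Theorem C

### Part 1

The Engel algebra has basis $X,Y,Z,Z'$, with nonzero brackets $[X,Y]=Z$ and $[X,Z]=Z'$. Suppose a Carnot group has this algebra as a graded quotient. After an orthogonal change of horizontal frame, two frame vectors map to such a pair $X,Y$ and the others map to zero. Solutions lift from the quotient, so it suffices to treat $\Delta=X^2+Y^2$ on the Engel group.

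Suppose that $\Delta\log p_t\ge-N/(2t)$ for some $N\ge0$. Then $\Phi_t=-4t\log p_t$ satisfies $\Delta\Phi_t\le2N$. Since $p_t\le p_t(o)=t^{-Q/2}p_1(o)$, the functions $\Phi_t$ are bounded below uniformly for $t\le1$. Also $\Phi_t\to d^2$ pointwise as $t\to0$. This is Varadhan's formula, which on Carnot groups follows from the Gaussian bounds in [V].

Let $\mathbf B_s$ be the diffusion from $o$ with generator $\Delta/2$. Itô's formula, localization and Fatou's lemma give $\mathbb E\Phi_t(g\mathbf B_s)\le\Phi_t(g)+Ns$. A second application of Fatou's lemma gives
$$\mathbb E\,d(g\mathbf B_s)^2\le d(g)^2+Ns.\tag{19}$$

The Engel group acts on $\mathbb R^3$ through the fields $X=\partial_x$ and $Y=\partial_y+x^2\partial_z$. The orbit map of the origin defines functions $x,y,z$ on the group. Along a unit-speed horizontal curve,
$$\dot x^2+\dot y^2=1,\qquad\dot z=x^2\dot y.$$
In particular, the excess $e=d-y$ is nonnegative.

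Consider a point with $d\le2$ and a unit-speed minimizer from $o$ to it. Then $e=\int(1-\dot y)$. Since $\dot x^2\le2(1-\dot y)$, Cauchy–Schwarz gives $\sup x^2\le4e$ along the curve. The negative part of $\dot y$ satisfies $\int(\dot y)_-\le e$. Hence, at the endpoint,
$$-z\le4e^2.\tag{20}$$

Take $g=e^Y$, so that $d(g)=1$. At $g\mathbf B_s$ we have
$$y=1+B_s^2,\qquad z=\int_0^s(B^1)^2\,dB^2,$$
where $B^1,B^2$ are the driving Brownian motions. By scaling, the event $\{z\le-s^{3/2}\}$ has a positive probability independent of $s$. Also $\mathbb P(d(g\mathbf B_s)\le2)\to1$ as $s\to0$. So (20) gives $\mathbb Ee\ge c's^{3/4}$ for small $s$, with $c'>0$.

Since $d^2\ge2d-1=2y-1+2e$, we obtain
$$\mathbb E\,d(g\mathbf B_s)^2\ge1+2c's^{3/4}.$$
This contradicts (19) as $s\to0$.

A rank-two Carnot group of step at least three has an Engel quotient: factor out the layers above the third and a hyperplane of the third layer. A free Carnot group of step at least three maps onto such a rank-two group. Together with Theorem A, this proves part 1.

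### Part 2

On the three-dimensional Heisenberg group, Lévy's formula gives, at points with zero central coordinate,
$$p_t(x,0)=\frac{C}{t^2}I(\varrho),\qquad\varrho=\frac{|x|^2}{4t},\qquad I(\varrho)=\int_{\mathbb R}\frac\lambda{\sinh\lambda}e^{-\varrho\lambda\coth\lambda}\,d\lambda.$$
The central derivative of $p_t$ vanishes at these points by symmetry. With $m=-I'/I$, we therefore have
$$t\big(|\nabla\log p_t|^2-\partial_t\log p_t\big)=2+\varrho\,m(m-1).$$

Use the expansions
$$\lambda\coth\lambda=1+\frac{\lambda^2}3-\frac{\lambda^4}{45}+O(\lambda^6),\qquad\frac\lambda{\sinh\lambda}=1-\frac{\lambda^2}6+O(\lambda^4).$$
Watson's lemma, in the variable $\lambda\coth\lambda-1$, gives the termwise differentiable expansion
$$e^{\varrho}I(\varrho)=\sqrt{3\pi/\varrho}\,\Big(1-\frac1{10\varrho}+O(\varrho^{-2})\Big).$$
Thus $m=1+\frac1{2\varrho}-\frac1{10\varrho^2}+O(\varrho^{-3})$, and
$$2+\varrho\,m(m-1)=\frac52+\frac3{20\varrho}+O(\varrho^{-2}).$$
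This exceeds $5/2$ for large $\varrho$, so $N>5$. ∎

## References

- [ABBF] M. Arnaudon, M. Bénéfice, M. Bonnefont, D. Féral, *A coupling strategy for Brownian motions at fixed time on Carnot groups using Legendre expansion*, preprint, 2024.
- [BBBQ] D. Bakry, F. Baudoin, M. Bonnefont, B. Qian, *Subelliptic Li–Yau estimates on three dimensional model spaces*, arXiv:0806.2547.
- [BG] F. Baudoin, N. Garofalo, *Curvature-dimension inequalities and Ricci lower bounds for sub-Riemannian manifolds with transverse symmetries*, J. Eur. Math. Soc. 19 (2017).
- [BoR] S. Borza, L. Rizzi, *Failure of the measure contraction property via quotients in higher-step sub-Riemannian structures*, arXiv:2505.09681.
- [BR] Z. Badreddine, L. Rifford, *Measure contraction properties for two-step analytic sub-Riemannian structures and Lipschitz Carnot groups*, Ann. Inst. Fourier 70 (2020).
- [BU] A. Bonfiglioli, F. Uguzzoni, *Representation formulas and Fatou–Kato theorems for heat operators on stratified groups*, Rend. Mat. Appl. 25 (2005).
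- [CLN] B. Chow, P. Lu, L. Ni, *Hamilton's Ricci Flow*, Amer. Math. Soc., 2006.
- [CY] H.-D. Cao, S.-T. Yau, *Gradient estimates, Harnack inequalities and estimates for heat kernels of the sum of squares of vector fields*, Math. Z. 211 (1992).
- [D] *Li–Yau inequalities for heat kernels on Dirichlet spaces*, arXiv:2612.09973.
- [Ha] R. S. Hamilton, *A matrix Harnack estimate for the heat equation*, Comm. Anal. Geom. 1 (1993).
- [J] N. Juillet, *Geometric inequalities and generalized Ricci bounds in the Heisenberg group*, Int. Math. Res. Not. (2009).
- [Le] P. Lévy, *Wiener's random function, and other Laplacian random functions*, Proc. Second Berkeley Symposium, 1951.
- [Li] H.-Q. Li, *The Carnot–Carathéodory distance on 2-step groups*, preprint, 2021.
- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
- [MZ] S.-C. Mao, Y. Zhang, *On gradient estimates of the heat semigroups on step-two Carnot groups*, arXiv:2405.08605.
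- [Pa] R. S. Palais, *A global formulation of the Lie theory of transformation groups*, Mem. Amer. Math. Soc. 22 (1957).
- [Qi] B. Qian, *Differential Harnack inequalities and Perelman type entropy formulae for subelliptic operators*, arXiv:1307.2326.
- [RV] M. Rudelson, R. Vershynin, *The Littlewood–Offord problem and invertibility of random matrices*, Adv. Math. 218 (2008).
- [V] N. Th. Varopoulos, *Small time Gaussian estimates of heat diffusion kernels. II. The theory of large deviations*, J. Funct. Anal. 93 (1990).
- [Z] Q. S. Zhang, *A sharp Li–Yau gradient bound on compact manifolds*, arXiv:2110.08933.
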